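\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\Bbbk}

\title[The Fukaya--Yamaguchi conjecture and the universal cover]{The Fukaya--Yamaguchi conjecture and the topology of the universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how far the topology of the universal cover controls the fundamental group under a lower curvature bound. In dimension five, we show that a bound on the mod $p$ Betti numbers of the universal cover forces a finite fundamental group to have a cyclic subgroup of bounded index. This proves the five-dimensional cases of the Fukaya--Yamaguchi conjecture, of Rong's almost cyclicity conjecture, and of the torsion in the center conjecture. In high dimensions, we show that even the diffeomorphism type of the universal cover gives no such control. Any family of finite groups allowed by the Kapovitch--Wilking theorem consists of quotients of fundamental groups of manifolds with positive Ricci curvature that are all covered by one fixed product of spheres.
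\end{abstract}

\maketitle

This paper concerns uniform restrictions on the fundamental groups of manifolds with a lower curvature bound. The central problem is the following conjecture \cite{FY92}.

\begin{conj}[Fukaya--Yamaguchi]\label{FY}
The fundamental group of a complete $n$-manifold of $\sec\ge0$ has an abelian subgroup of index at most $C(n)$.
\end{conj}

Bru\`e, Naber and Semola proved it for $n\le4$ \cite{BNS25}, and Wiemeler proved it in the presence of suitable torus actions \cite{Wie26}. Two further conjectures are closely related. Rong conjectured that for a closed manifold of $\sec>0$ the subgroup can be taken cyclic, and confirmed this under pinching or symmetry assumptions \cite{Ro96,Ro99}. Kapovitch, Petrunin and Tuschmann conjectured that the fundamental group of an almost non-negatively curved manifold has a nilpotent subgroup of index at most $C(n)$ whose torsion is central \cite{KPT10}. They verified this for towers of bundles with fixed fibers \cite{KPT18}. To our knowledge, all three conjectures have been open in dimension five.

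Two general results are known for Ricci curvature. We say that a nilpotent group has \textit{length at most $r$} if it has a central series with $r$ cyclic quotients. The first result combines the generalized Margulis lemma with the diameter ratio theorem.

\begin{thm}\cite{KW11}\label{KW}
Let $M$ be a closed $n$-manifold with finite fundamental group and
$$\Ric\ge-(n-1),\quad \diam(M)\le D.$$
Then $\diam(\widetilde M)\le \widetilde D(n,D)$, and $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n,D)$ and length at most $n$.
\end{thm}

\begin{thm}\cite{MRW08,PR18}\label{PR}
If in addition $\mathrm{vol}(B_1(\tilde p))\ge v>0$ on $\widetilde M$, then $\pi_1(M)$ has an abelian subgroup of index at most $C(n,D,v)$.
\end{thm}

Pan and Rong conjectured that the volume condition can be dropped \cite[Section 2.4]{PR18}. Bru\`e, Naber and Semola disproved this in dimensions $n\ge9$ \cite{BNS26}, starting from $4$-manifolds with unbounded Betti numbers. Under a lower bound on sectional curvature, Gromov's theorem bounds the Betti numbers of $\widetilde M$. It is therefore natural to ask whether topological control of $\widetilde M$ can replace the volume condition in Theorem \ref{PR}. Our first main result says that in dimension five it can, and with a stronger conclusion.

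\begin{thm}\label{main_five}
Given $D,b>0$, there is a constant $C(D,b)$ with the following property.

Let $M$ be a closed $5$-manifold with finite fundamental group and
$$\Ric\ge-4,\quad \diam(M)\le D,\quad b_2(\widetilde M;\F_p)\le b\ \text{ for all primes }p.$$
Then $\pi_1(M)$ has a cyclic subgroup of index at most $C(D,b)$.
\end{thm}

This settles the three conjectures in dimension five.

\begin{thm}\label{main_conj}
There is a constant $C$ such that the following holds for every complete $5$-manifold $M$.\\
(1) If $M$ is closed, $\sec\ge0$ and $\pi_1(M)$ is finite (for instance, if $M$ is closed and $\sec>0$), then $\pi_1(M)$ has a cyclic subgroup of index at most $C$.\\
(2) If $\sec\ge0$, then $\pi_1(M)$ has an abelian subgroup of index at most $C$.\\
(3) If $M$ is closed and almost non-negatively curved, then $\pi_1(M)$ has a nilpotent subgroup of index at most $C$ whose torsion lies in its center.
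\end{thm}

Our second main result says that in high dimensions no topological condition satisfied by products of spheres can replace the volume condition. It is a converse to Theorem \ref{KW} in which the universal cover is fixed.

\begin{thm}\label{main_spheres}
Given positive integers $r$ and $C$, there is a product of spheres $N=N(r,C)$ with the following property.

Let $G$ be a finite group that has a nilpotent subgroup of index at most $C$ and length at most $r$. Then there is a closed manifold $M$ of $\Ric>0$ such that $\widetilde M$ is diffeomorphic to $N$ and $\pi_1(M)$ surjects onto $G$.
\end{thm}

By Theorem \ref{KW}, a hypothesis of this form on $G$ is necessary.

\begin{cor}\label{main_cor}
For each $c\ge1$, there are a product of spheres $N$ and closed manifolds $M_i$ of $\Ric>0$ with $\widetilde M_i$ diffeomorphic to $N$, such that no subgroup of index at most $i$ in $\pi_1(M_i)$ is solvable of derived length at most $c$.
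\end{cor}

With $c=1$, the conjectures of \cite[Section 2.4]{PR18} fail even for a fixed universal cover that admits $\sec\ge0$. We do not settle Conjecture \ref{FY} for $n\ge6$. Corollary \ref{main_cor} shows that a proof in all dimensions has to use sectional curvature for more than the topology of $\widetilde M$.

As a by-product, the diffeomorphism group of a simply connected product of spheres need not be Jordan. Its finite subgroups need not even be two-step nilpotent up to bounded index, which answers \cite[Question 1.5]{CPS22}. The examples in \cite{CPS22,Sz23} are built from bundles over tori and involve two-step groups.

We outline the proofs. The difficulty in Theorem \ref{main_five} is that $H_2(\widetilde M;\Z)$ may have torsion of arbitrarily large order, on which $\pi_1(M)$ may act nontrivially. Suppose that $(\Z/q)^2$ acts freely on $\widetilde M$. Its cohomology ring has no higher products with fewer than $q$ inputs. When $q$ exceeds the total Betti number, the action therefore has an algebraic model like that of a free action of a $2$-torus. In dimension five, a determinant rules out such a model.

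Theorem \ref{main_spheres} has a topological and a geometric part. First, the self-equivalences of a high-dimensional lens space have finite homotopy groups in low degrees. Consequently a lens space bundle over a nilmanifold is induced, in this range, from a finite quotient of the fundamental group. Iterating this observation gives free actions on complexes homotopy equivalent to a fixed product of spheres. Second, we pass from complexes to manifolds of $\Ric>0$ in a dimension that does not depend on the number of cells. The tool is the following extension of the surgery of Sha and Yang \cite{SY91}.

\begin{thm}\label{main_surgery}
Let $Y$ be a closed manifold of $\Ric>0$, and let $U\subseteq Y$ be a compact smooth domain such that $Y$ is obtained from $U$ by attaching handles of index at least $3$. Then $\partial(U\times D^{k+1})$ admits $\Ric>0$ for every $k\ge2$.
\end{thm}

Section 2 treats dimension five. Sections 3--5 prove Theorem \ref{main_spheres} and are independent of Section 2.

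\tableofcontents

\section{Preliminaries}

We collect the main results that we quote. Manifolds and actions are smooth, and corners are always rounded. Second fundamental forms are taken with respect to the outward normal, so that a Euclidean ball has $\II>0$. A closed manifold is \textit{almost non-negatively curved} if it carries metrics with $\sec\cdot\,\diam^2\ge-\epsilon$ for every $\epsilon>0$.

\begin{thm}\cite{Gro81}\label{Gromov}
A closed $n$-manifold of $\sec\ge-1$ and $\diam\le D$ has total Betti number at most $C(n,D)$ over every field.
\end{thm}

\begin{thm}\cite{KPT10}\label{KPT}
Let $M$ be an almost non-negatively curved $n$-manifold. Then $\pi_1(M)$ has a nilpotent subgroup of index at most $C(n)$. Moreover, a finite cover of $M$ fibers over a nilmanifold, with a closed simply connected fiber of total Betti number at most $C(n)$.
\end{thm}

For the last bound, see also \cite[Section 3]{Wie26}.

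\begin{thm}\cite[Theorem 1.2]{Mu19}\label{Jordan}
Let $N$ be a closed connected manifold that has $\chi(N)\ne0$ or is an integral homology sphere. Then every finite group acting effectively on $N$ has an abelian subgroup whose index is bounded in terms of $\dim N$ and $H_*(N;\Z)$.
\end{thm}

\begin{thm}\cite{Pe97,BWW19}\label{glue}
Let $X_1,X_2$ be compact manifolds of $\Ric>0$ whose boundaries are identified by an isometry. If $\II_1+\II_2>0$, then $X_1\cup X_2$ admits $\Ric>0$.
\end{thm}

\begin{thm}\cite{GPT98}\label{GPT}
Let $Y$ be a principal circle bundle over a closed manifold of $\Ric>0$. If $\pi_1(Y)$ is finite, then $Y$ admits $\Ric>0$.
\end{thm}

\begin{thm}\cite{Wa71}\label{Wall}
Let $W$ be a compact manifold of dimension at least $6$ such that $(W,\partial W)$ is $2$-connected. Then $W$ is obtained from a collar of $\partial W$ by attaching handles of index at least $3$.
\end{thm}

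Finally, a finitely generated nilpotent group $\Gamma$ is good in the sense of Serre \cite[I.2.6]{Se97}. In particular, for every finite abelian group $A$ with trivial action, inflation gives an isomorphism
\begin{equation}\label{good}
\varinjlim_{\Delta}H^*(\Gamma/\Delta;A)\cong H^*(\Gamma;A),
\end{equation}
where $\Delta$ runs over the normal subgroups of finite index.

\section{Fundamental groups in dimension five}

In Section 2.1, we rule out free actions of large abelian groups of rank two. We deduce Theorem \ref{main_five} in Section 2.2 and Theorem \ref{main_conj} in Section 2.3.

\subsection{Free actions of rank two}

\begin{prop}\label{rank_two}
Let $N$ be a closed simply connected $5$-manifold and let $q$ be a power of a prime $p$. If $(\Z/q)^2$ acts freely on $N$, then
$$q\le 2+2b_2(N;\F_p).$$
\end{prop}

We may assume that $q\ge3$. Let $A=(\Z/q)^2$ and let $\kk$ be the algebraic closure of $\F_p$. The group algebra is
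$$R=\kk[A]=\kk[x,y]/(x^q,y^q).$$
We give it an internal grading with $\deg x=\deg y=1$. Then
$$E=\mathrm{Ext}_R^*(\kk,\kk)=\Lambda(u_1,u_2)\otimes\kk[t_1,t_2],$$
where $u_i$ has cohomological and internal degree $1$, while $t_i$ has cohomological degree $2$ and internal degree $q$. Below, ``degree'' means cohomological degree, and $E$ has zero differential.

The next lemma plays the role of the Hirsch--Brown model for torus actions \cite{AP93}. It makes no assumption on the action of $A$ on homology.

\begin{lem}\label{model}
Suppose that $A$ acts freely on a closed manifold $N$ and that $\ell=\dim H_*(N;\kk)<q$. Then there is a differential graded $E$-module $(P,d)$ with a homogeneous $E$-basis $w_1,\dots,w_\ell$ such that\\
(1) $\deg w_1\le\dots\le\deg w_\ell$, and exactly $b_i(N;\F_p)$ of these degrees equal $i$;\\
(2) $dw_j\in Ew_1+\dots+Ew_{j-1}$ for all $j$;\\
(3) $H^*(P)$ is finite-dimensional.
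\end{lem}

\begin{proof}
We use two standard facts; see \cite{Ke01} or \cite[Chapter I]{Sei08}. First, by Kadeishvili's theorem, $E$ has a strictly unital $A_\infty$-structure $(m_j)$ that is quasi-isomorphic to $\mathrm{RHom}_R(\kk,\kk)$. Here $m_1=0$, $m_2$ is the product, and $m_j$ has degree $2-j$. Constructing it from a graded resolution of $\kk$, we may assume that every $m_j$ preserves the internal degree. Second, the triangulated subcategory generated by $\kk$ in the derived category of $R$ is equivalent to the homotopy category of twisted complexes over $(E,(m_j))$.

We claim that $m_j=0$ for $3\le j<q$. Apply $m_j$ to monomials that contain altogether $a$ factors $u_i$ and $b$ factors $t_i$. If a monomial with $a'$ and $b'$ such factors occurs in the result, then
$$a'+qb'=a+qb,\qquad a'+2b'=a+2b+2-j.$$
Hence $(q-2)(b'-b)=j-2$, which is impossible for $3\le j<q$.

Let $C$ be the chain complex over $\kk$ of an $A$-invariant triangulation of $N$. The only simple $R$-module is $\kk$. Refining the Postnikov tower of $C$ by composition series of its homology modules, we obtain a tower
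$$C=C_\ell\to C_{\ell-1}\to\dots\to C_0=0$$
in the derived category. The fiber of $C_j\to C_{j-1}$ is a copy of $\kk$ in homological degree $n_j$, where $n_1\le\dots\le n_\ell$ and exactly $b_i(N;\F_p)$ of the $n_j$ equal $i$. Thus $C$ corresponds to a twisted complex with $\ell$ generators. It is given by a strictly triangular $\ell\times\ell$ matrix $\delta$ over $E$ satisfying
$$\sum_j\pm m_j(\delta,\dots,\delta)=0.$$
The complex of morphisms from this twisted complex to $\kk$ is $P=\bigoplus_jEw_j$, where $\deg w_j=n_j$, with differential
$$d\phi=\sum_j\pm m_j(\phi,\delta,\dots,\delta).$$
By triangularity, every term with $\ell$ or more copies of $\delta$ vanishes. So only $j\le\ell<q$ can contribute to either sum, and by the claim only $j=2$ does. Therefore $P$ is an ordinary differential graded $E$-module satisfying (1) and (2). Since the action is free,
$$H^*(P)=\mathrm{Ext}^*_R(C,\kk)=H^*(N/A;\kk),$$
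which gives (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank_two}]
Put $b=b_2(N;\F_p)$. By Poincar\'e duality, the mod $p$ Betti numbers of $N$ are $1,0,b,b,0,1$. Suppose that $q>2+2b$. Take $P$ from Lemma \ref{model} and put $\overline P=P/(u_1,u_2)P$. This is a differential graded module that is free over $\kk[t_1,t_2]$. For $\xi\in\kk^2$, let $\overline P_\xi$ be the $\Z/2$-graded complex obtained from $\overline P$ by setting $t_i=\xi_i$.

\noindent\textbf{Claim:} $\overline P_\xi$ is acyclic for every $\xi\ne0$.

Say $\xi_1\ne0$. By (3), $t_1$ acts nilpotently on $H^*(P)$, so $P[t_1^{-1}]$ is acyclic. By (2), it is a semifree $E[t_1^{-1}]$-module. Hence it has an $E[t_1^{-1}]$-linear contracting homotopy. This homotopy descends to the quotient $\overline P_\xi$, and the claim follows.

The ring $\kk[t_1,t_2]$ lies in even degrees. So in $\overline P$, the differential of a basis element of degree $0$ or $2$ involves only basis elements of odd degree at most $2$, by (1) and (2). There are none. Thus the differential of $\overline P$ is given by a single square matrix, which maps the span of the $b+1$ basis elements of degrees $3,\dots,3,5$ to the span of those of degrees $0,2,\dots,2$. Its determinant is either zero or homogeneous of degree
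$$(4b+6)-2b=2b+6,$$
that is, a form of degree $b+3$ in $t_1,t_2$. Since $\kk$ is algebraically closed, it vanishes at some $\xi\ne0$. This contradicts the claim.
\end{proof}

\subsection{Cyclic subgroups of bounded index}

\begin{lem}\label{pgroup}
Let $q=p^i$ with $i\ge1$. Let $P$ be a finite $p$-group that contains no copy of $(\Z/q)^2$ and whose subgroups are all generated by at most $r$ elements. Then $P$ has a cyclic subgroup of index at most $2q^{r^2+r+2}$.
\end{lem}

\begin{proof}
Let $A$ be a maximal normal abelian subgroup of $P$. It is its own centralizer. It has at most one cyclic factor of order at least $q$. So the subgroup $Z$ of $q$-th powers in $A$ is cyclic, normal in $P$, and of index at most $q^r$ in $A$. Let $P_1$ be the centralizer of $Z$. An automorphism of $A$ that is trivial on $Z$ differs from the identity by an element of $\mathrm{Hom}(A/Z,A)$, a group of order at most $q^{r^2}$. Hence $[P_1:Z]\le q^{r^2+r}$.

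Write $Z=\langle a\rangle$ and $|Z|=p^m$. The group $P/P_1$ embeds in $(\Z/p^m)^\times$. Its elements congruent to $1$ modulo $p$ (modulo $4$ if $p=2$) form a cyclic subgroup of index at most $2$, say of order $p^j$. It remains to show that $j<2i$.

Suppose that $j\ge2i$. Choose $b\in P$ representing a generator $\lambda$ of this subgroup. Then $m>j$, and $\lambda-1$ is $p^{m-j}$ times a unit. Let $p^e\ge p^j$ be the order of $b$ modulo $Z$, and write $b^{p^e}=a^t$. As $a^t$ commutes with $b$, the integer $t$ is divisible by $p^j$, hence by $q^2$. The element $c=b^{p^{e-i}}$ acts on $Z$ by a unit congruent to $1$ modulo $p^{m-i}$, so it commutes with $a^q$. Therefore $c'=ca^{-t/q}$ satisfies $(c')^q=1$ and has order $q$ modulo $Z$. Since $m-i\ge i$, it commutes with $a^{p^{m-i}}$. These two elements generate $(\Z/q)^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_five}]
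By Theorem \ref{KW}, $\pi_1(M)$ has a nilpotent subgroup $H$ of bounded index and length at most $5$. Every subgroup of $H$ is generated by five elements, and $H$ is the product of its Sylow subgroups $H_p$. Put $B=2+2b$.

If $p>B$, then $p$ is odd and $H_p$ contains no $(\Z/p)^2$ by Proposition \ref{rank_two}. Hence $H_p$ is cyclic. If $p\le B$, choose a power $q$ of $p$ with $B<q\le B^2$. By Proposition \ref{rank_two} and Lemma \ref{pgroup}, $H_p$ has a cyclic subgroup of index at most $2B^{64}$. The product of these cyclic groups over all $p$ is cyclic and has index at most $(2B^{64})^B$ in $H$.
\end{proof}

\subsection{Sectional curvature}

\begin{proof}[Proof of Theorem \ref{main_conj}]
In this proof, ``bounded'' means bounded by an absolute constant. Suppose first that $M$ is closed with finite fundamental group and carries a metric of $\sec\ge-1$ and $\diam\le1$. By Theorems \ref{KW} and \ref{Gromov}, the Betti numbers of $\widetilde M$ are bounded over every field. So Theorem \ref{main_five} applies. This proves (1), and also (2) and (3) for closed manifolds with finite fundamental group.

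(2) The remaining cases follow the method of \cite{BNS25}. If $M$ is open, we replace it by the product of its soul \cite{CG72} with a flat torus. So let $M$ be closed with $\Gamma=\pi_1(M)$ infinite. By \cite{CG71}, $\Gamma$ is virtually abelian and $\widetilde M=N\times\R^k$, where $N$ is closed and simply connected and $\dim N\le4$. Moreover, $\Gamma\subseteq\mathrm{Isom}(N)\times\mathrm{Isom}(\R^k)$. Its projection to the second factor is crystallographic, so it has an abelian subgroup of bounded index by Bieberbach's theorem.

Let $K$ be the closure of the projection to the first factor. Its identity component $K_0$ is a torus, and $K=K_0\Phi$ for a finite subgroup $\Phi$. The finite groups $K_j=\{g\in K_0: g^{j!}=e\}\Phi$ increase and have dense union. The manifold $N$ is a point, a homotopy sphere, or a $4$-manifold with $\chi>0$ whose homology is free of bounded rank. By Theorem \ref{Jordan}, each $K_j$ has an abelian subgroup of bounded index. A Hausdorff sublimit of these subgroups is an abelian subgroup of bounded index in $K$. Intersecting the preimages in $\Gamma$ of the two abelian subgroups proves (2).

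(3) Let $\pi_1(M)$ be infinite. By Theorem \ref{KPT}, $\widetilde M$ is homotopy equivalent to a closed simply connected manifold $F$ with $\dim F\le4$ and bounded Betti numbers. Let $\Gamma\subseteq\pi_1(M)$ be a nilpotent subgroup of bounded index that acts trivially on $H_{\dim F}(\widetilde M;\Z)$. Its torsion subgroup $T$ is finite and acts freely on $\widetilde M$.

If $\dim F$ is even, then $|T|$ divides $\chi(F)>0$ (see \cite[Chapter IX]{Br82}). So $|T|$ is bounded, and the centralizer of $T$ in $\Gamma$ is the required subgroup.

Otherwise $F\simeq S^3$, and the Sylow subgroups of $T$ are cyclic or generalized quaternion. The squares in $T$ generate a characteristic cyclic subgroup $Z$ of index at most $4$. The first $k$-invariant of $\widetilde M/Z$ generates $H^4(Z;\Z)$ and is fixed by $\Gamma$. Hence each element of $\Gamma$ acts on $Z$ by a unit $\lambda$ with $\lambda^2=1$. By nilpotency, $\lambda\equiv1$ modulo every prime that divides $|Z|$. So $\lambda=1$ on the odd part of $Z$, and there are at most four possible values of $\lambda$. Thus the centralizer $\Gamma_1$ of $Z$ has index at most $4$ in $\Gamma$. In $T_1=T\cap\Gamma_1$ the subgroup $Z$ is central, so at most $|\mathrm{Aut}(T_1/Z)|\cdot|\mathrm{Hom}(T_1/Z,Z)|$ automorphisms of $T_1$ are trivial on $Z$. This number is bounded, and the centralizer of $T_1$ in $\Gamma_1$ is the required subgroup.
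\end{proof}

\section{Nilpotent groups and products of spheres}

This section contains the topological part of Theorem \ref{main_spheres}. Building free actions one sphere at a time from fibrations is a well-known method; see \cite{AS01}. The point here is that the dimensions of the spheres do not depend on the group. We achieve this by enlarging the group at each step. Put
$$\Pi_h=S^3\times S^9\times\dots\times S^{3^h}.$$

\begin{prop}\label{complex}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group of Hirsch length $h$, and let $\Gamma_1$ be a subgroup of finite index. Then there are a normal subgroup $\Gamma_0\subseteq\Gamma_1$ of finite index in $\Gamma$ and a finite connected simplicial complex $K$ such that
$$\pi_1(K)\cong\Gamma/\Gamma_0,\qquad \widetilde K\simeq\Pi_h,\qquad\dim K\le\dim\Pi_h.$$
\end{prop}

\begin{lem}\label{factor}
Let $\Gamma$ be a finitely generated nilpotent group. Let $Q$ be a simply connected space with finitely many nonzero homotopy groups, all of them finite. Then every map $B\Gamma\to Q$ factors up to homotopy through $B(\Gamma/\Delta)$ for some normal subgroup $\Delta$ of finite index.
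\end{lem}

\begin{proof}
We use induction over the Postnikov tower of $Q$, whose stages $Q_i\to Q_{i-1}$ are principal $K(\pi_i,i)$-fibrations. Suppose that the map to $Q_{i-1}$ factors through $B(\Gamma/\Delta)$. The obstruction to lifting $B(\Gamma/\Delta)\to Q_{i-1}$ lies in $H^{i+1}(\Gamma/\Delta;\pi_i)$ and vanishes on $\Gamma$. By \eqref{good}, it vanishes after shrinking $\Delta$. The resulting lift, pulled back to $B\Gamma$, differs from the given map by the action of a class in $H^i(\Gamma;\pi_i)$. By \eqref{good} again, this class comes from $\Gamma/\Delta$ after shrinking $\Delta$, and we correct the lift by it.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complex}]
We use induction on $h$. For $h=0$, let $K$ be a point. For $h\ge1$, choose a central element $z\ne e$ such that $\Gamma'=\Gamma/\langle z\rangle$ is torsion-free, and choose $n\ge2$ with $z^n\in\Gamma_1$. Put
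$$\Lambda=\Gamma/\langle z^n\rangle,\qquad\Lambda_1=\Gamma_1/\langle z^n\rangle,\qquad Z=\Z/n.$$
Then $\Lambda$ is a central extension of $\Gamma'$ by $Z$. Its class in $H^2(\Gamma';Z)$ is the reduction of an integral class, namely that of $\Gamma$.

\textbf{Step 1:} Fibrations by lens spaces.

Let $k=3^h$ and $L=S^k/Z$, where $Z\subseteq S^1$ acts by complex scalars. Let $\mathcal A$ be the monoid of self-maps of $L$ homotopic to the identity. The space $B\mathcal A$ is simply connected and carries a universal fibration with fiber $L$. The canonical class in $H^1(L;Z)$ transgresses to a class $u\in H^2(B\mathcal A;Z)$. Let $X$ be a connected complex with $\pi_2(X)=0$, and let $\phi:X\to B\mathcal A$ be a map. The fundamental group of the induced total space is a central extension of $\pi_1(X)$ by $Z$. With the appropriate sign convention for $u$, its class maps to $\phi^*u$ under the injection $H^2(\pi_1(X);Z)\to H^2(X;Z)$.

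The circle $S^1/Z$ acts freely on $L$ with simply connected quotient. Hence $u$ pulls back to a generator of $H^2(B(S^1/Z);Z)$. Since the class of $\Lambda$ has an integral lift, there is a map
$$c:B\Gamma'\to B(S^1/Z)\to B\mathcal A$$
such that $c^*u$ is the class of $\Lambda$.

\textbf{Step 2:} Passing to a finite quotient.

The space $L$ is simple. By Federer's spectral sequence \cite{Fe56}, $\pi_i(\mathcal A)$ has a finite filtration by subquotients of the groups $H^j(L;\pi_{i+j}(L))$. Let $1\le i\le k-1$. As $k$ is odd, $\pi_{i+j}(L)$ is finite unless $i+j=k$. In that case $0<j<k$, and $H^j(L;\Z)$ is finite. So $\pi_i(B\mathcal A)$ is finite for $i\le k$.

Let $B\mathcal A\to Q$ be the Postnikov section that kills the homotopy groups above degree $k$. The class $u$ comes from $Q$, and
\begin{equation}\label{bij}
[X,B\mathcal A]\to[X,Q]\ \text{ is bijective whenever }\dim X\le k.
\end{equation}
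By Lemma \ref{factor}, the map $B\Gamma'\to Q$ induced by $c$ factors through some $\bar c:B(\Gamma'/\Delta)\to Q$. Let $G_\Delta$ be the central extension of $\Gamma'/\Delta$ by $Z$ with class $\bar c^*u$. Then $\Lambda$ is the fiber product
$$\Lambda\cong\Gamma'\times_{\Gamma'/\Delta}G_\Delta.$$
In particular, $\Delta\times\{e\}$ is a subgroup of finite index in $\Lambda$. Define $\Gamma_1'\subseteq\Delta$ by $\Gamma_1'\times\{e\}=(\Delta\times\{e\})\cap\Lambda_1$.

\textbf{Step 3:} The complex $K$.

Apply the induction assumption to $(\Gamma',\Gamma_1')$ to obtain $\Gamma_0'$ and $K'$. Then $\dim K'\le k$ and $\pi_2(K')=0$. By \eqref{bij}, the composite
$$K'\to B(\Gamma'/\Gamma_0')\to B(\Gamma'/\Delta)\overset{\bar c}\longrightarrow Q$$
lifts to $B\mathcal A$. The induced fibration is trivial over each cell of $K'$. So its total space is homotopy equivalent to a finite simplicial complex $K$ with $\dim K\le\dim K'+k$. By Step 1,
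$$\pi_1(K)\cong(\Gamma'/\Gamma_0')\times_{\Gamma'/\Delta}G_\Delta=\Lambda/(\Gamma_0'\times\{e\}).$$
Let $\Gamma_0$ be the preimage of $\Gamma_0'\times\{e\}$ in $\Gamma$. It is contained in $\Gamma_1$.

Finally, the map $\widetilde{K'}\to Q$ is null-homotopic, because it factors through the universal cover of $B(\Gamma'/\Gamma_0')$. By \eqref{bij}, the fibration becomes trivial over $\widetilde{K'}$. Hence $\widetilde K\simeq\widetilde{K'}\times S^k\simeq\Pi_h$.
\end{proof}

\section{Weighted Ricci curvature and convex boundary}

We prove Theorem \ref{main_surgery} in this section. We encode the sphere factor by a weight, as in \cite{Lo03}. Other constructions of positive weighted Ricci curvature appear in \cite{RT,Li26}. For a metric $g$, a function $f$ and a number $\mu>0$, put
$$\mathcal R^\mu(g,f)=\Ric+\nabla^2f-\mu^{-1}df\otimes df.$$
This tensor is non-decreasing in $\mu$. It does not change when $g$ is scaled by a constant or a constant is added to $f$.

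\begin{defn}
A compact manifold $U$ is \textit{$\mu$-admissible} if it carries a pair $(g,f)$ such that $\mathcal R^\mu(g,f)>0$ and $\partial U$ is empty or strictly convex.
\end{defn}

\begin{prop}\label{drill}
Let $U^d$ be $\mu$-admissible, and let $\Sigma\subseteq U$ be a compact neat submanifold of codimension at least $3$. Then the complement of an open tubular neighborhood of $\Sigma$ is $(\mu+\mu_0)$-admissible for every $\mu_0>0$.
\end{prop}

We write $m=\dim\Sigma$ and $l=d-m-1\ge2$, and fix the constants
$$K_0=d-2+\frac{(d-2)^2}{\mu_0},\quad\beta_0=\frac1{4K_0},\quad\eta_0=\frac{\beta_0}{1-\beta_0},\quad\kappa=(d-2)\eta_0.$$
Note that $\eta_0\le1/(3K_0)$ and $\kappa=(m+l-1)\eta_0$.

\subsection{A model neck}

On $\R^m\times(\R^{l+1}\setminus\{0\})$, let $g_E$ be the Euclidean metric, let $\rho$ be the distance to $\R^m\times\{0\}$, and put $\sigma=-\log\rho$.

\begin{lem}\label{neck}
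There are numbers $\sigma_0<\sigma_1$ and smooth functions $\bar w$, $F$ and $\lambda>0$ of $\sigma$, defined on a neighborhood of $(-\infty,\sigma_1]$, such that the metric
$$\bar g=e^{2\bar w}\Big(g_E+(\lambda^2-1)\frac{d\sigma\otimes d\sigma}{|\nabla\sigma|_{g_E}^2}\Big)$$
has the following properties:\\
(1) $\bar w=\beta_0\sigma$, $\lambda=1$ and $F=(d-2)\beta_0\sigma$ for $\sigma\le\sigma_0$;\\
(2) $\mathcal R^{\mu_0}(\bar g,F)>0$;\\
(3) the boundary of $\{\sigma\le\sigma_1\}$ is strictly convex.
\end{lem}

\begin{proof}
We look for the pair in the form
$$\bar g=dt^2+a(t)^2g_{\R^m}+h(t)^2g_{S^l},\qquad F=-\kappa\log t+\mathrm{const}.$$
Let a dot denote the derivative in $\tau=\log t$, and put
$$\eta=-\dot a/a,\qquad y=\dot h/h,\qquad z=t/h.$$
Then $\dot z=(1-y)z$. By the warped product formulas, $t^2\mathcal R^{\mu_0}(\bar g,F)$ is diagonal. Its eigenvalues along $\partial_t$, $\R^m$ and $S^l$ are
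\begin{align*}
R_1&=\kappa-\kappa^2/\mu_0-m(\eta+\eta^2-\dot\eta)-l(\dot y+y^2-y),\\
R_2&=\dot\eta+\eta\,(ly-1+\kappa-m\eta),\\
R_3&=(l-1)z^2-\dot y-y\,(ly-1+\kappa-m\eta).
\end{align*}

For $\tau\ge0$ we use the pair in (1). It corresponds to $t=(1+\eta_0)\rho^{1-\beta_0}$, $a=\rho^{-\beta_0}$ and $h=\rho^{1-\beta_0}$. There $\eta=\eta_0$, $y=1$ and $z=1+\eta_0$. Hence $R_2>0$, $R_3=(l-1)(\eta_0+\eta_0^2)>0$, and $R_1$ is a constant
$$\theta\ge\eta_0(l-1-K_0\eta_0)>0.$$

We now prescribe $\eta$ and $y$ smoothly as $\tau$ decreases from $0$. For a small $\delta>0$, we always keep
$$0<\eta\le\eta_0,\quad\dot\eta\ge0,\quad-\delta\le y\le1+\delta,\quad|\dot y|\le\delta.$$
Then $R_1\ge\theta-3l\delta>0$ and $\kappa-m\eta>0$ throughout. There are three stages.

First, keep $\eta=\eta_0$. Raise $y$ to $1+\delta$, hold it there on a long interval, and lower it back to $1$. Here $R_2>0$ because $y\ge1$. Also $z\ge1+\eta_0$, so $R_3>0$ if $\delta$ is small, regardless of the length of the interval. We now fix such a $\delta<1/l$. By lengthening the interval, we can make the final value $z_*$ of $z$ as large as we wish.

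Second, keep $y=1$ and raise $\dot\eta/\eta$ from $0$ to $2$. Again $R_2>0$, and $z=z_*$.

Third, keep $\dot\eta=2\eta$ and lower $y$ from $1$ to $0$ on an interval of length $2/\delta$, arriving with $\dot y>0$. Continue a little further, so that $y$ becomes negative while $y+\eta$ stays positive. Here $R_2\ge\eta(1+ly)>0$ and $z\ge e^{-3/\delta}z_*$.

If $z_*$ is large enough, then $R_3>0$ in the last two stages. This gives (2). Near the end, $a$ and $h$ both have negative derivative in $t$, and the outward normal is $-\partial_t$. This gives (3). Finally, $\log(h/a)$ has derivative $y+\eta>0$ everywhere. So $\rho=h/a$ is a coordinate that extends the original one. In this coordinate $\bar g$ has the stated form, with $e^{\bar w}=a$ and $\lambda=a^{-1}dt/d\rho$.
\end{proof}

\subsection{Removing a submanifold}

\begin{proof}[Proof of Proposition \ref{drill}]
After an isotopy, $\Sigma$ meets $\partial U$ orthogonally. We extend $U$, $\Sigma$, $g$ and $f$ slightly beyond $\partial U$. Let $r$ be the distance to $\Sigma$ and let $\nu$ be the outward unit normal of $\partial U$. Let $b$ be a smooth function that is negative in the interior of $U$ and equals the signed distance to $\partial U$ near $\partial U$.

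Since $\nu$ is tangent to $\Sigma$ along $\partial\Sigma$, the function $\partial_\nu(r^2)$ on $\partial U$ vanishes to second order along $\partial\Sigma$. So $\partial_\nu\log r$ is bounded near $\Sigma$. For a large constant $A$, the function
$$s=-\log r+Ab$$
therefore satisfies $\partial_\nu s\ge0$ on $\partial U$ near $\Sigma$. It also satisfies
$$|\nabla s|=\frac{1+O(r)}r,\qquad\Delta s=-(l-1+O(r))|\nabla s|^2.$$

\textbf{Step 1:} A conformal change on $U\setminus\Sigma$.

Let $w=w(s)$ and $\beta=w'$, with $0\le\beta\le\beta_0$. Put
$$g_1=e^{2w}g,\qquad f_1=f+(d-2)w.$$
This is the time change studied in \cite{HS22}. The Hessian of $w$ cancels in the conformal change formulas, which give
$$\Ric_{g_1}+(d-2)\nabla^2_{g_1}w=\Ric_g-(\Delta w)g-(d-2)\,dw\otimes dw.$$
We also have
$$\nabla^2_{g_1}f\ge\nabla^2_gf-3|\nabla f||\nabla w|\,g,\qquad\frac{df_1\otimes df_1}{\mu+\mu_0}\le\frac{df\otimes df}{\mu}+\frac{(d-2)^2}{\mu_0}dw\otimes dw.$$
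Combining these, we obtain
$$\mathcal R^{\mu+\mu_0}(g_1,f_1)\ge\mathcal R^\mu(g,f)+\big(\beta(l-1-O(r))-K_0\beta^2-\beta'\big)|\nabla s|^2g.$$
For a large $s_0$, independent of $\beta$, the expression in brackets is at least $\beta/2-\beta'$ on $\{s\ge s_0\}$.

Choose $w=0$ for $s\le s_0$. On $[s_0,s_0+1]$, let $\beta$ rise to a positive constant while staying so small in $C^1$ that $\mathcal R^\mu(g,f)$ dominates the last term. After that, let $\beta$ rise with $\beta'\le\beta/4$ until it reaches $\beta_0$, and keep it equal to $\beta_0$. Then $\mathcal R^{\mu+\mu_0}(g_1,f_1)>0$ on $U\setminus\Sigma$. The second fundamental form of $\partial U$ becomes $e^w(\II+\beta\,\partial_\nu s\cdot g)$, which is positive.

\textbf{Step 2:} Inserting the neck.

For large $S$, consider
$$U_S=U\cap\{s\le S+\sigma_1\},\qquad\mathcal N_S=U_S\cap\{s\ge S+\sigma_0-2\}.$$
On a neighborhood of $\mathcal N_S$, define
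\begin{align*}
g_S&=e^{2w(S)+2\bar w(s-S)}\Big(g+(\lambda(s-S)^2-1)\frac{ds\otimes ds}{|\nabla s|_g^2}\Big),\\
f_S&=f+(d-2)w(S)+F(s-S).
\end{align*}
By Lemma \ref{neck}(1), this pair equals $(g_1,f_1)$ where $s\le S+\sigma_0$. We extend it by $(g_1,f_1)$ to the rest of $U_S$.

Let $S\to\infty$ and $x_S\in\mathcal N_S$, and rescale $g$ by the constant $e^{2(S-Ab(x_S))}$. After passing to a subsequence, the manifolds pointed at $x_S$ converge smoothly to $\R^m\times\R^{l+1}$, and $\Sigma$ converges to $\R^m\times\{0\}$. Moreover, $s-S\to\sigma$ and $f-f(x_S)\to0$. So, up to constants, $(g_S,f_S)$ converges smoothly to $(\bar g,F)$. The boundary $\partial U$ either disappears or converges to the product of a hyperplane of $\R^m$ with $\R^{l+1}$, which is totally geodesic for $\bar g$. We conclude the following, uniformly on $\mathcal N_S$ and in the rescaled metrics:\\
(a) for large $S$, the tensor $\mathcal R^{\mu+\mu_0}(g_S,f_S)$ and the second fundamental form of $\{s=S+\sigma_1\}$ have a positive lower bound independent of $S$;\\
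(b) the second fundamental form of $\partial U$ tends to zero.

\textbf{Step 3:} Restoring convexity.

Let $\psi$ be a compactly supported smooth function on $\R$ with $\psi(0)=0$ and $\psi'(0)=1$. Let $\chi\ge0$ be smooth, equal to $0$ near $(-\infty,\sigma_0-2]$ and to $1$ on $[\sigma_0-1,\infty)$. Multiply $g_S$ by $e^{2\phi}$, where
$$\phi=\delta\,\psi(e^Sb)\,\chi(s-S).$$
On the support of $\phi$ we have $b=O(e^{-S})$, so $\phi$ is $O(\delta)$ in $C^2$ for the rescaled metrics. Hence (a) persists for a small $\delta>0$ independent of $S$.

Along $\partial U$, the function $\phi$ vanishes and has non-negative outward derivative. So the part of $\partial U$ with $s\le S+\sigma_0-1$ remains strictly convex, by Step 1. On the rest of $\partial U\cap U_S$, the rescaled outward derivative of $\phi$ is at least a fixed positive multiple of $\delta$. By (b), this part also is strictly convex for large $S$.

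Thus $U_S$ has two strictly convex faces, which meet transversally. Near their intersection, write $U_S=\{\max(b_1,b_2)\le0\}$, where $b_1,b_2$ have positive definite Hessians and independent gradients. Replace $\max$ by a regularized maximum. This is a smooth convex function, with non-negative partial derivatives of sum one, that equals $\max$ outside a thin neighborhood of the diagonal. It rounds the corner and gives a smooth strictly convex boundary. The resulting domain is diffeomorphic to the complement of an open tubular neighborhood of $\Sigma$.
\end{proof}

\subsection{Closing the boundary}

\begin{prop}\label{close}
If $U^d$ is $k$-admissible for an integer $k\ge2$, then $\partial(U\times D^{k+1})$ admits $\Ric>0$.
\end{prop}

\begin{proof}
Put $v=e^{-f/k}$, and give $X_1=U\times S^k$ the metric $g+\epsilon^2v^2g_{S^k}$. Its Ricci tensor has no mixed terms. It equals $\Ric_g-kv^{-1}\nabla^2v=\mathcal R^k(g,f)$ along $U$, and $(k-1)(\epsilon v)^{-2}+O(1)$ on unit vectors along $S^k$. So it is positive for small $\epsilon$. The second fundamental form of $\partial X_1$ is that of $\partial U$ along $\partial U$, and is $O(1)$ along $S^k$.

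Let $(D,g_D)$ be a strictly convex spherical cap of dimension $k+1$ whose boundary is the unit sphere. Let $\varphi$ solve $\Delta\varphi=-1$ on $D$ with $\varphi|_{\partial D}=0$. For a constant $A$, give $X_2=\partial U\times D$ the metric
$$e^{2\alpha}g|_{\partial U}+\epsilon^2v^2g_D,\qquad\alpha=A\epsilon^2\varphi.$$
Its boundary is isometric to $\partial X_1$. For unit vectors $X$ along $\partial U$ and $V$ along $D$, the formulas for a doubly warped product give
\begin{align*}
\Ric(X,X)&=e^{-2\alpha}O(1)+v^{-2}\big(A-(d-1)A^2\epsilon^2|\nabla\varphi|_{g_D}^2\big),\\
\Ric(V,V)&\ge c\,\epsilon^{-2}-O(1+A+A^2\epsilon^2),\\
\Ric(X,V)&=(d+k-2)(X\log v)(V\alpha)=O(A\epsilon).
\end{align*}
Here $A\epsilon^2\le1$, and $c>0$ and the implied constants are independent of $A$ and $\epsilon$. So $\Ric>0$ if we first fix $A$ large and then take $\epsilon$ small. The second fundamental form of $\partial X_2$ is $O(A\epsilon)$ along $\partial U$ and at least a positive multiple of $\epsilon^{-1}$ along $S^k$. Neither second fundamental form has mixed terms. Hence $\II_1+\II_2>0$ for small $\epsilon$, and Theorem \ref{glue} applies to $X_1\cup X_2=\partial(U\times D^{k+1})$.
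\end{proof}

\begin{proof}[Proof of Theorem \ref{main_surgery}]
With $f=0$, the manifold $Y$ is $1$-admissible. Removing a handle of index $j$ amounts to removing a tubular neighborhood of its cocore, which is a neat disk of codimension $j\ge3$. We remove the handles in reverse order, applying Proposition \ref{drill} with increments $\mu_0$ whose sum is at most $1$. So $U$ is $2$-admissible, hence $k$-admissible, and Proposition \ref{close} applies.
\end{proof}

\section{Positive Ricci curvature with a fixed universal cover}

We now combine Sections 3 and 4.

\begin{lem}\label{thick}
Let $Y^d$ be a closed manifold of $\Ric>0$. Let $K$ be a finite connected simplicial complex with $d\ge\max\{6,2\dim K+3\}$, and let $K\to Y$ be a $2$-connected map. Deform it to an embedding and let $U$ be a smooth regular neighborhood of its image. Then for every $k\ge2$, the manifold $\partial(U\times D^{k+1})$ admits $\Ric>0$, and its projection to $U\simeq K$ is $k$-connected.
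\end{lem}

\begin{proof}
Put $W=Y\setminus\mathrm{int}\,U$. As $K$ has codimension at least $3$, the inclusions identify the fundamental groups of $\partial U$, $U$, $W$ and $Y$. By excision, $H_2(\widetilde W,\partial\widetilde W)=H_2(\widetilde Y,\widetilde U)=0$. So $(W,\partial W)$ is $2$-connected by the Hurewicz theorem, and Theorems \ref{Wall} and \ref{main_surgery} give the metric. The last statement holds because $U\times D^{k+1}$ is obtained from its boundary by attaching cells of dimension at least $k+1$.
\end{proof}

To apply the lemma, we need ambient manifolds of bounded dimension that approximate $BG$.

\begin{lem}\label{ambient}
Given $r\ge0$ and $j\ge2$, there is $d(r,j)$ such that the following holds for every $d\ge d(r,j)$. Every finite nilpotent group $G$ of length at most $r$ is the fundamental group of a closed $d$-manifold $Y$ of $\Ric>0$ with $\pi_i(Y)=0$ for $2\le i\le j$.
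\end{lem}

\begin{proof}
We can multiply $Y$ by any sphere of dimension greater than $j$. So it suffices to find $Y$ in one dimension that depends only on $r$ and $j$. We use induction on $r$, starting with $Y=S^{j+1}$ for $r=0$.

Let $Z\subseteq G$ be a central cyclic subgroup such that $G'=G/Z$ has length at most $r-1$. Embed $Z$ in $S^1$ and form the compact Lie group $\widehat G=(G\times S^1)/Z$. Its component group is $G'$, and $\widehat G/G$ is a circle. So $BG\to B\widehat G$ is a principal circle bundle. Let $K$ be a finite $(j+1)$-dimensional complex with a $(j+1)$-connected map to $B\widehat G$. For example, take a skeleton of the quotient of a large Stiefel manifold by $\widehat G$.

Let $Y'$ be the manifold for $G'$ in dimension $\max\{d(r-1,j),2j+5\}$. The map $K\to B\widehat G\to BG'$ lifts to a $2$-connected map $K\to Y'$. Lemma \ref{thick} with $k=j+1$ gives a closed manifold $X$ of $\Ric>0$ and a $(j+1)$-connected map $X\to B\widehat G$. Let $Y\to X$ be the pullback of the circle bundle. Then $Y\to BG$ is $(j+1)$-connected. In particular $\pi_1(Y)=G$ is finite, and $Y$ admits $\Ric>0$ by Theorem \ref{GPT}.
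\end{proof}

\begin{thm}\label{cofinal}
For each $h\ge1$, there is $e(h)\ge2$ with the following property. Let $\Gamma$ be a finitely generated torsion-free nilpotent group of Hirsch length $h$, and let $\Gamma_1$ be a subgroup of finite index. Then for some normal subgroup $\Gamma_0\subseteq\Gamma_1$ of finite index, $\Gamma/\Gamma_0$ acts freely on
$$N_h=\Pi_h\times S^{e(h)}$$
and preserves a metric of $\Ric>0$.
\end{thm}

\begin{proof}
Take $\Gamma_0$ and $K$ from Proposition \ref{complex}. The group $G=\Gamma/\Gamma_0$ has length at most $h$. Put $j=\dim\Pi_h$ and $d=\max\{d(h,j),2j+3\}$, and take $Y^d$ from Lemma \ref{ambient}. The classifying map $K\to BG$ lifts to a $2$-connected map $K\to Y$. By Lemma \ref{thick}, $M=\partial(U\times D^3)$ admits $\Ric>0$, has fundamental group $G$, and has universal cover $\partial(\widetilde U\times D^3)$.

It remains to identify $\widetilde U$. Since $d>2j$, a homotopy equivalence $\Pi_h\to\widetilde U$ can be deformed to an embedding in the interior. The manifold $\widetilde Y$ is $j$-connected, so its tangent bundle is trivial over $\Pi_h$. As $\Pi_h$ is stably parallelizable, the normal bundle is stably trivial. It has rank $d-j>j$, so it is trivial. The complement in $\widetilde U$ of an open tubular neighborhood of $\Pi_h$ is simply connected, and so are its two boundary components, by general position. By excision and duality, it is an $h$-cobordism. The $h$-cobordism theorem gives $\widetilde U\cong\Pi_h\times D^{d-j}$. Hence $\widetilde M\cong\Pi_h\times S^{d-j+2}$.
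\end{proof}

\begin{proof}[Proof of Theorem \ref{main_spheres}]
We use coinduction. If a subgroup $A$ of finite index in a group $B$ acts isometrically on $X$, then $B$ acts isometrically on the Riemannian product $\mathrm{Map}_A(B,X)\cong X^{[B:A]}$, and evaluation at the identity is $A$-equivariant. In particular, a finite group $\Phi$ acts freely and isometrically on the product of round spheres
$$N_\Phi=\prod_{g\ne e}\mathrm{Map}_{\langle g\rangle}(\Phi,S^3),$$
where each $\langle g\rangle$ acts freely on $S^3$.

The group $G$ has a normal nilpotent subgroup $H$ of index at most $C!$ and length at most $r$. So $G$ is a quotient of the free group $F$ of rank $r+C!$. Let $F_1\subseteq F$ be the preimage of $H$. Given $r$ and $C$, there are only finitely many possibilities for $F_1$. Let $F_2$ be the $(r+1)$-st term of the lower central series of $F_1$, and put
$$B=F/F_2,\qquad\Gamma=F_1/F_2,\qquad\Phi=F/F_1.$$
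Then $\Gamma$ is a finitely generated torsion-free nilpotent group, say of Hirsch length $h$. The group $B$ surjects onto $G$, and the kernel $\Gamma_1$ has finite index in $\Gamma$.

Apply Theorem \ref{cofinal} to $(\Gamma,\Gamma_1)$. Then $B$ acts isometrically on
$$\mathrm{Map}_\Gamma(B,N_h)\times N_\Phi.$$
This product of spheres has $\Ric>0$, and its diffeomorphism type depends only on $F_1$. The stabilizer of any point lies in $\Gamma$, because of the second factor. Because of the first, it equals the intersection $\Gamma_*$ of the conjugates of $\Gamma_0$ in $B$. So the finite group $B/\Gamma_*$ acts freely, and it surjects onto $G$.

Finally, let $N$ be the product of these manifolds over all possibilities for $F_1$. For a given $G$, we use round metrics and the trivial action on the other factors, and take $M=N/(B/\Gamma_*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
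Let $G_p$ be the group of upper unitriangular matrices of size $2^c+1$ over $\F_p$. Its derived length is $c+1$, and its length is bounded in terms of $c$. Apply Theorem \ref{main_spheres} to $G_p$ with a prime $p>i$ to obtain $M_i$. A subgroup of index at most $i$ in $\pi_1(M_i)$ has image of index less than $p$ in the $p$-group $G_p$. So it surjects onto $G_p$.
\end{proof}

\end{document}
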